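\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Bulk universality for matrices of interacting spins\\ at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider real symmetric random matrices whose entries are the spins of a Gibbs measure. We assume that the discrete Hessian of the Hamiltonian is bounded in operator norm, by an arbitrary constant, and that the local fields have light tails. We prove a local law down to the scale $N^{-1+\eps}$, delocalization of the bulk eigenvectors, and GOE eigenvalue statistics at fixed energy. No decay of correlations is required. The results apply at every positive temperature to Ising and Potts models, including the critical planar Ising model, to exponential random graphs, and to the Sherrington--Kirkpatrick and mixed $p$-spin glasses.
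\end{abstract}

\section{Introduction}

Let $X_N$ be a real symmetric random $N\times N$ matrix. We write $\lambda_1\le\dots\le\lambda_N$ for the eigenvalues of $H_N=X_N/\sqrt N$ and set
\[
\mu_N=\frac1N\sum_{j=1}^N\delta_{\lambda_j}.
\]
For i.i.d.\ entries with mean zero and variance one, $\mu_N$ converges to Wigner's semicircle law \cite{W}. Under moment assumptions much more is true. Near an energy inside the spectrum, on the scale $1/N$ of their spacing, the eigenvalues behave like those of the Gaussian orthogonal ensemble (GOE) \cite{ESY,TV,BEYY}. This is called bulk universality.

Hochst\"attler, Kirsch and Warzel \cite{HKW}, following Friesen and L\"owe \cite{FL}, investigated matrices whose entries are the spins of a magnet. For Curie--Weiss spins they proved the semicircle law at inverse temperature $\beta\le1$, and they showed that the norm of the matrix detects the phase transition at $\beta=1$. The case $\beta>1$ was treated in \cite{KK}, and a local semicircle law was obtained in \cite{FKK}. These works exploit the de Finetti representation of the Curie--Weiss measure, which depends on exchangeability.

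A second line of work establishes universality for matrices with weakly correlated entries \cite{Che,AEK,EKS,EHR}. Its most general results \cite{EKS,EHR} require bounds on the cumulants of all orders. In particular, the covariance matrix of the entries must have an essentially bounded norm. For a spin system this means that one has to control the phase it is in, and it excludes a diverging susceptibility. The following example is out of reach of both approaches.

\begin{definition}\label{def:ising}
Let $(\tau_\alpha)_{\alpha\in\{1,\dots,N\}^2}$ be $\pm1$-valued with probability proportional to $\exp(\beta\sum\tau_\alpha\tau_{\alpha'})$, where the sum runs over pairs of nearest neighbours. The \emph{Ising ensemble} is given by $X_N(i,j)=X_N(j,i)=\tau_{(i,j)}$ for $i\le j$.
\end{definition}

At the critical temperature the correlations of these entries decay only like the power $-1/4$ of the distance. The spectra of such matrices have been studied in the physics literature \cite{SSM,OSM}.

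We show that the local statistics in the bulk do not feel phase transitions at all. Our assumptions concern only the Hamiltonian, not the correlations it produces, and they contain no smallness condition. They are also independent of the way in which the spins are arranged in the matrix. To our knowledge, bulk universality was not previously known for the critical Ising ensemble or for low temperature spin glasses.

The proof runs a Glauber dynamics in equilibrium and follows the conditional expectation of the final matrix. This is a martingale with jumps. We choose the flip rates so that, on average, its noise has the covariance of the GOE. The interaction disturbs this picture only by an amount which is small with the remaining time. Thus we need control of the dynamics over short times only, and this is available at every temperature.

Several ideas are borrowed. We follow the resolvent along random characteristics as von Soosten and Warzel \cite{vSW} did for independent entries with a density. A Bernoulli flow for Erd\H os--R\'enyi graphs appears in \cite{HK}. Our gradient estimate is a Bochner computation in the tradition of Bakry and \'Emery, cf.\ \cite{BCDP}. A bound on the discrete Hessian by a \emph{small} constant is a known criterion for fast mixing \cite{AJKPV}. One concentration estimate is modelled on \cite{Cha}, and the comparison with a Gaussian divisible matrix is modelled on \cite{BY}. The final step is a theorem of Landon, Sosoe and Yau \cite{LSY}.

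Section~\ref{sec:results} contains the assumptions and the results. The local law is proved in Section~\ref{sec:local} and universality in Section~\ref{sec:univ}. In Section~\ref{sec:ex} we verify the assumptions for the models named in the abstract.

\section{The local law and universality}\label{sec:results}

Let $I=\{(i,j):1\le i<j\le N\}$. For $a=(i,j)\in I$ put $B_a=e_ie_j^T+e_je_i^T$. We identify $(j,i)$ with $(i,j)$. For $\sigma\in\{-1,1\}^I$ let $\sigma^a$ be the configuration with $\sigma_a$ reversed, and define $\partial_af$ by
\[
f(\sigma^a)-f(\sigma)=-2\sigma_a\,\partial_af(\sigma).
\]
The function $\partial_af$ does not depend on $\sigma_a$, and $\partial_a\partial_b=\partial_b\partial_a$. A Hamiltonian $U:\{-1,1\}^I\to\R$ has the \emph{local fields} $h_a=\partial_aU$ and the \emph{Hessian} $J_{ab}=\partial_a\partial_bU$.

\begin{definition}\label{def:spin}
A \emph{spin ensemble} is a sequence of random matrices
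\[
H=H_N=A+\frac1{\sqrt N}\sum_{a\in I}d_a\sigma_aB_a ,
\]
where $A$ is real symmetric and $\sigma$ has probability proportional to $e^{U(\sigma)}$. The data $(A,d,U)$ depend on $N$ and may be random, in which case this is the conditional law of $\sigma$. With constants $K,K_\lambda\ge1$ independent of $N$ we require $\|A\|\le N^K$, $K^{-1}\le d_a\le K$, and
\begin{align}
\max_\sigma\|J(\sigma)\|&\le K,\label{A1}\\
\E\exp\Big(\lambda\sum_{a\in S}|h_a|\Big)&\le K_\lambda^{|S|}\qquad\text{for all $\lambda>0$ and $S\subset I$.}\label{A2}
\end{align}
\end{definition}

Here $\|\cdot\|$ is the operator norm. Condition \eqref{A2} is automatic for bounded local fields. The matrix $A$ holds the diagonal entries, and the numbers $d_a$ will allow us to treat spins with more than two values.

We write $G(z)=(H-z)^{-1}$, $m(z)=N^{-1}\tr G(z)$ and $G_{xy}=x^TGy$. An event holds \emph{with overwhelming probability} (w.o.p.) if for every $D$ its probability is at least $1-N^{-D}$ for large $N$.

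\begin{theorem}\label{th:local}
Let $H$ be a spin ensemble, $\kappa>0$ and $0<\eps\le1/10$. There are $C,c,r>0$ such that for any deterministic set $\cV$ of at most $N^2$ real unit vectors the following holds w.o.p.
\begin{enumerate}
\item $\im m(z)\le C$ whenever $\im z\ge N^{-c}$.
\item If $\im z_*\ge N^{-c}$ and $\im m(z_*)\ge\kappa$, then all $z$ with $|z-z_*|\le r$ and $\im z\ge N^{-1+\eps}$ satisfy
\[
|m(z)-m(z_*)|\le C\big(|z-z_*|^{1/5}+N^{-c}\big),\qquad\max_{x,y\in\cV}|G_{xy}(z)|\le C .
\]
\end{enumerate}
\end{theorem}

At low temperature $\mu_N$ need not have a deterministic limit. We therefore measure the density of states on the matrix itself, by
\[
\rho_N(E)=\frac1\pi\im m\Big(E+\frac{i}{\log N}\Big).
\]
Let $p_k$ be the correlation functions of the $\mathrm{Sine}_1$ process of intensity one, the bulk limit of the GOE \cite{M}.

\begin{theorem}\label{th:univ}
Let $H$ be a spin ensemble, $E\in\R$, $k\ge1$, $O\in C_c^\infty(\R^k)$ and $\chi\in C_c^\infty((0,\infty))$. Then, as $N\to\infty$,
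\[
\E\bigg[\chi(\rho_N(E))\bigg(\sum_{\substack{i_1,\dots,i_k\\ \text{distinct}}}O\big(N(\lambda_{i_1}-E),\dots,N(\lambda_{i_k}-E)\big)-\int O\Big(\frac{\alpha}{\rho_N(E)}\Big)p_k(\alpha)\,d\alpha\bigg)\bigg]\to0 .
\]
\end{theorem}

If a global law is known, it upgrades automatically.

\begin{corollary}\label{cor}
Suppose that for a spin ensemble $\mu_N$ converges weakly in probability to a deterministic probability measure $\mu$ with Stieltjes transform $m_\mu$. Then $\mu$ has a bounded continuous density $\rho$. If $\rho>0$ on $[E_1,E_2]$ and $\eps>0$, then:
\begin{enumerate}
\item $\sup|m(E+i\eta)-m_\mu(E+i\eta)|\to0$ in probability, where the supremum is over $E\in[E_1,E_2]$ and $N^{-1+\eps}\le\eta\le1$.
\item With probability tending to one, all normalized eigenvectors $u$ with eigenvalue in $[E_1,E_2]$ satisfy $\|u\|_\infty^2\le CN^{-1+\eps}$.
\item For each $E\in[E_1,E_2]$ the point process $\{N\rho(E)(\lambda_j-E)\}_j$ converges in distribution to $\mathrm{Sine}_1$.
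\end{enumerate}
\end{corollary}

\begin{proof}
For fixed $z$ and $z_*$ the bounds of Theorem~\ref{th:local} on $m$ pass to $m_\mu$. So $\im m_\mu$ is bounded. At two nearby points its values are either both at most $\kappa$ or obey a H\"older estimate. As $\kappa$ is arbitrary, $\im m_\mu$ is uniformly continuous, which gives the density $\rho$.

Now use Theorem~\ref{th:local} with $z_*=E+i\eta_*$ for a small fixed $\eta_*$, and recall that $m\to m_\mu$ locally uniformly in probability. This gives the first claim, and in particular $\rho_N(E)\to\rho(E)$. The second follows from $u_j^2\le\eta\im G_{jj}(\lambda+i\eta)$, where $\lambda$ is the eigenvalue of $u$.

For the third, take $0\le\chi\le1$ with $\chi=1$ near $\rho(E)$. The weight $\chi(\rho_N(E))$ changes the probability measure by $o(1)$ in total variation. Under the weighted measure all correlation functions converge by Theorem~\ref{th:univ}, and they determine $\mathrm{Sine}_1$.
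\end{proof}

\begin{remark}
The cutoff $\chi$ discards few eigenvalues. If $\rho_N(E)<\kappa$, then at most $2\pi\kappa N/\log N$ eigenvalues lie within $1/\log N$ of $E$. Hence at most $C\kappa RN$ eigenvalues $\lambda\in[-R,R]$ have $\rho_N(\lambda)<\kappa$. For bounded entries $X_N(i,j)$, at most $CN/R^2$ eigenvalues lie outside $[-R,R]$. We make no claim about the spectral edges, and the exponents $1/5$ and $c$ are not optimized.
\end{remark}

\begin{remark}
Neither \eqref{A1} nor \eqref{A2} can be omitted. Take $A=0$ and $d_a=1$. The Hamiltonian $U=N\sum_a\sigma_a$ has $J=0$ and freezes all spins. Next, let $U$ be the indicator function of the event that $H$ has no eigenvalue in $[0,1/N]$. Then $|h_a|\le1/2$ and the semicircle law holds. But the probability of this event tends to $ep/(ep+1-p)$ instead of its $\mathrm{Sine}_1$ value $p\in(0,1)$.
\end{remark}

\section{Proof of the local law}\label{sec:local}

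Fix $\kappa$ and $\eps$, and put $\delta=\eps/100$. Constants may depend on $\kappa,\eps,K$ and the $K_\lambda$, and $N$ is large. We add $e_1,\dots,e_N$ to $\cV$. For any real symmetric matrix with resolvent $G$ at $z$ we write $\eta=\im z$, $m=N^{-1}\tr G$ and $\Lambda=\max_{x,y\in\cV}|G_{xy}|$. Then $|m|\le\Lambda\le1/\eta$, and the Ward identity reads
\begin{equation}\label{ward}
|Gx|^2=\eta^{-1}\im G_{xx},\qquad\tr|G|^2=N\eta^{-1}\im m .
\end{equation}

We begin with the dynamics. Let $\psi(x)$ equal $0$ for $x\le0$, $x^2$ for $0\le x\le1$, and $2x-1$ for $x\ge1$. For $s\in[0,1]$ put $\ell_s=1+\frac\delta2\log\min(1/s,N)$ and
\[
\theta_a=e^{-\psi(|h_a|-\ell_s)},\qquad v_a=\theta_a\cosh(h_a)\,e^{-\sigma_ah_a},\qquad c_a=\frac{v_a}{4d_a^2}.
\]
The generator $L_sf(\sigma)=\sum_ac_a\big(f(\sigma^a)-f(\sigma)\big)$ is reversible for the Gibbs measure. Since $\psi(x)\ge2x-1$, and since $\sigma_a$ has conditional law $e^{\sigma_ah_a}/(2\cosh h_a)$,
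\begin{equation}\label{rates}
0<v_a\le e^3\min(s^{-\delta},N^\delta),\qquad\E\big[v_a\,\big|\,\text{data},\ (\sigma_b)_{b\ne a}\big]=\theta_a .
\end{equation}
The second identity is the reason for our choice of rates; the factor $\theta_a$ is merely a cutoff. With reversibility it gives
\begin{equation}\label{dirichlet}
\E[g\,L_sf]=-\sum_a\E\Big[\frac{\theta_a}{2d_a^2}\,\partial_af\,\partial_ag\Big].
\end{equation}
Define symmetric matrices $Y_s(\sigma)$ by
\[
\partial_sY_s=L_sY_s,\qquad Y_0=H .
\]
Each $Y_s(\sigma)$ is an average of values of $H$, so $\|Y_s\|\le N^K+K\sqrt N$. The proof rests on two propositions. The first says that for small $s$ a spin flip acts on $Y_s$ almost as it acts on $H$.

\begin{proposition}\label{prop:grad}
For all $s$ and $\sigma$ we have $\partial_aY_s=d_aN^{-1/2}Z_a$, where $Z_a=B_a+R_a$ and $R_a=\sum_bQ_{ab}B_b$ with a matrix $Q$ of norm $\|Q\|\le Cs^{1-\delta}$.
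\end{proposition}

For complex vectors $p,q$ we have $\sum_a|p^TB_aq|^2\le2|p|^2|q|^2$. Hence the proposition gives
\begin{equation}\label{R}
\sum_a|p^TR_aq|^2\le Cs^{2-2\delta}|p|^2|q|^2,\qquad\sum_a|R_aq|^2\le CNs^{2-2\delta}|q|^2,\qquad\|R_a\|\le Cs^{1-\delta}.
\end{equation}

The parameter $s$ is the remaining time. Let $\sigma(s)$ be the Markov process with generator $L_s$ which starts in the Gibbs measure at $s=1$ and runs \emph{down} to $s=0$. Every $\sigma(s)$ is Gibbs distributed. The matrix $M_s=Y_s(\sigma(s))$ is a martingale, and $M_0$ has the law of $H$. Let $G_s,m_s,\Lambda_s$ refer to $M_s$. A \emph{characteristic} is a solution of
\[
\frac{dz_s}{ds}=m_s(z_s),\qquad\eta_s:=\im z_s>0 .
\]
As $\eta_s$ increases with $s$, every characteristic extends up to $s=1$.

For $1\le n\le10$ we call $(s,z)$ \emph{$n$-good} if
\[
\eta\ge N^{-1+\eps}/n,\qquad\Lambda_s(z)\le nN^\delta,\qquad\kappa/n\le\im m_s(z)\le n\,s^{-10/9}\eta .
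\]
``Good'' means $10$-good. At a good point,
\begin{equation}\label{good}
\eta^{-1}\le Cs^{-10/9},\qquad\|R_a\|\le N^{1/8}\eta,\qquad\eta\le C,\qquad|z|\le N^{K+2}.
\end{equation}
The second bound follows from the first, \eqref{R} and $\eta\ge1/N$. The last two hold because $z$ is within $10/\kappa$ of the spectrum.

\begin{proposition}\label{prop:flow}
There is a constant $C$ such that w.o.p.\ the following holds with $e(s)=C(s^{1/4}+N^{-\eps/4})$. If a characteristic is $9$-good on an interval $[s_0,s_1]$, then for $x,y\in\cV$
\begin{align*}
|m_{s_1}(z_{s_1})-m_{s_0}(z_{s_0})|&\le e(s_1)\sup_{s_0\le s\le s_1}\im m_s(z_s),\\
\big|\big(G_{s_1}(z_{s_1})-G_{s_0}(z_{s_0})\big)_{xy}\big|&\le e(s_1)\sup_{s_0\le s\le s_1}\Lambda_s(z_s).
\end{align*}
\end{proposition}

We prove the two propositions first and then deduce Theorem~\ref{th:local} by a deterministic argument.

\subsection{Proof of Proposition~\ref{prop:grad}}

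Write $L_s=\sum_b\varphi_b\partial_b$ with $\varphi_b=-2\sigma_bc_b$, and set $\Gamma_{ab}=\partial_a\varphi_b$. As a function of $h_b$, $\log v_b$ has a bounded, Lipschitz derivative. Moreover $h_b(\sigma^a)=h_b-2\sigma_aJ_{ab}$ with $|J_{ab}|\le K$. Taylor's formula gives, for $a\ne b$,
\[
\Gamma_{ab}=J_{ab}\varphi_b'+O(v_bJ_{ab}^2),\qquad|\varphi_b'|\le Cv_b ,
\]
where the prime is the derivative in $h_b$. Also $|\Gamma_{aa}|\le Cs^{-\delta}$. The matrix $(J_{ab}^2)$ has row and column sums at most $K^2$. By \eqref{A1}, \eqref{rates} and the Schur test,
\begin{equation}\label{Gamma}
\|\Gamma\|\le Cs^{-\delta},\qquad\sum_{b\ne a}\Gamma_{ab}^2/c_b\le Cs^{-\delta}.
\end{equation}

For $y\in\R^I$ let $f_s$ solve $\partial_sf_s=L_sf_s$ with $f_0=\sum_ay_a\sigma_a$, and put $w_a=\partial_af_s-y_a$. We use the product rule $\partial_a(fg)=f\,\partial_ag+(\partial_af)\,g(\sigma^a)$ and the identity $w_b(\sigma^a)=w_b-2\sigma_a\partial_bw_a$. They give
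\[
\partial_sw_a=L_sw_a+\big(\Gamma(w+y)\big)_a-2\sigma_a\sum_{b\ne a}\Gamma_{ab}\,\partial_bw_a .
\]
Since $L_s(w_a^2)=2w_aL_sw_a+4\sum_bc_b(\partial_bw_a)^2$, we obtain
\[
(\partial_s-L_s)|w|^2=2\langle w,\Gamma(w+y)\rangle-4\sum_{a\ne b}\Big(c_b(\partial_bw_a)^2+\sigma_aw_a\Gamma_{ab}\,\partial_bw_a\Big).
\]
Completing the square bounds the last term by $\sum_{a\ne b}w_a^2\Gamma_{ab}^2/c_b$. By \eqref{Gamma} the right hand side is therefore at most $Cs^{-\delta}(|w|^2+|w||y|)$. At $s=0$ we have $w=0$, and $L_s|w|^2\le0$ at a maximizing configuration. Gronwall's lemma yields $\max_\sigma|w|\le Cs^{1-\delta}|y|$. If $\widetilde Q$ is the matrix of the linear map $y\mapsto w(\sigma)$, the claim holds with $Q_{ab}=\widetilde Q_{ab}d_b/d_a$.\qed

\subsection{Proof of Proposition~\ref{prop:flow}}

A flip at $a$ adds $\Delta_a=-2\sigma_ad_aN^{-1/2}Z_a$ to $M_s$. Let $G^{(a)}$ be the resolvent after this flip, so that
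\begin{equation}\label{expand}
G^{(a)}-G=-G\Delta_aG+G\Delta_aG^{(a)}\Delta_aG .
\end{equation}
As $s$ decreases, $M_s$ moves between jumps with velocity $-\sum_ac_a\Delta_a$, and $z_s$ moves with velocity $-m$. Hence $G_s(z_s)$ is the sum of its compensated jumps and a process with drift
\begin{equation}\label{drift}
G\cE G,\qquad\cE=\frac1N\sum_av_aZ_aG^{(a)}Z_a-m\mathbf 1 .
\end{equation}
We estimate the two parts after two preparatory lemmas.

\begin{lemma}\label{lem:flip}
Let a real symmetric matrix have $\Lambda\le N^{1/50}$ at $z$. Let $\Delta=uN^{-1/2}(B_a+R)$ with $|u|\le2K$, $R$ real symmetric and $\|R\|\le N^{1/8}\eta$. For $x,y\in\cV$, adding $\Delta$ to the matrix changes $G_{xy}$ by at most $N^{-1/3}$, and $|(G\Delta G)_{xy}|\le N^{-1/3}$.
\end{lemma}

\begin{proof}
First add $\Delta'=uN^{-1/2}R$. Since $\|G\Delta'\|\le CN^{-3/8}$, the entry changes by at most $2\|\Delta'\||Gx||Gy|\le CN^{-3/8}\Lambda$. Then add $uN^{-1/2}B_a$. The resolvent identity now involves only entries indexed by $\cV$, and it gives a change of at most $CN^{-1/2}\Lambda^2$. The same two bounds apply to $G\Delta G$.
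\end{proof}

\begin{lemma}\label{lem:cutoff}
For each $s$, w.o.p.\ and uniformly in $s$, we have $\max_i\frac1N\sum_{j\ne i}(1-\theta_{ij})\le Cs^2$. If $s\le N^{-1/4}$, then w.o.p.\ $\theta_a=1$ for all $a$.
\end{lemma}

\begin{proof}
Note that $\theta_a=1$ unless $|h_a|>\ell_s$. For $s\le N^{-1/4}$ we have $\ell_s\ge\frac\delta8\log N$, and it suffices to use \eqref{A2} with $|S|=1$ and large $\lambda$. Otherwise take $\lambda=4/\delta$, so that $e^{-\lambda\ell_s}\le s^2$. The probability that $l$ fields in a given row exceed $\ell_s$ in modulus is at most $\binom Nl(K_\lambda s^2)^l$. For $l=\lceil e^2K_\lambda Ns^2\rceil\ge\sqrt N$ this is at most $e^{-l}$.
\end{proof}

\begin{lemma}\label{lem:drift}
At every good point $\|\cE\|\le CN^{2\delta}$. For each $s$, w.o.p.\ and uniformly in $s$,
\[
\|\cE\|\le C\big(s^{2/5}+N^{-\eps/3}\big)\qquad\text{for all $z$ such that $(s,z)$ is good.}
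\]
\end{lemma}

\begin{proof}
\emph{The terms containing $R_a$.} By \eqref{ward} and Lemma~\ref{lem:flip},
\[
\sum_a|G^{(a)}B_aq|^2\le2\sum_{i\ne j}|q_j|^2\,\frac{\im G_{ii}+N^{-1/3}}{\eta}\le CN\,\frac{\im m}{\eta}\,|q|^2 .
\]
We combine this with \eqref{R}, $\|G^{(a)}\|\le1/\eta$ and the Cauchy--Schwarz inequality. For unit vectors $p,q$ we find
\begin{equation}\label{Rterms}
\frac1N\sum_av_a\big|p^T\big(Z_aG^{(a)}Z_a-B_aG^{(a)}B_a\big)q\big|\le Cs^{-\delta}\bigg(s^{1-\delta}\sqrt{\frac{\im m}{\eta}}+\frac{s^{2-2\delta}}{\eta}\bigg)\le Cs^{2/5}.
\end{equation}
For $a=(i,j)$ we have $|p^TB_aG^{(a)}B_aq|\le CN^\delta(|p_i|+|p_j|)(|q_i|+|q_j|)$. Hence
\begin{equation}\label{abs}
\frac1N\sum_av_a\big|p^TZ_aG^{(a)}Z_aq\big|\le CN^{2\delta},
\end{equation}
which proves the first claim.

\emph{The main term.} In $N^{-1}\sum_av_aB_aG^{(a)}B_a$ we may replace $G^{(a)}$ by $G$ at a cost of $CN^{\delta-1/3}$ in norm. The off-diagonal entries are then $v_{ij}G_{ij}/N$. By \eqref{ward} they form a matrix of Hilbert--Schmidt norm at most $CN^\delta(\im m/N\eta)^{1/2}\le CN^{-\eps/3}$. The $i$th diagonal entry equals
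\[
m-\frac{G_{ii}}N-\frac1N\sum_{j\ne i}(1-\theta_{ij})G_{jj}+\frac1N\sum_{j\ne i}\xi_{ij}G_{jj},\qquad\xi_a=v_a-\theta_a .
\]
By Lemma~\ref{lem:cutoff} the first sum contributes at most $Cs^2/\eta\le Cs^{8/9}$ w.o.p. It remains to bound the second.

\emph{The fluctuation of the rates.} Condition on the data. Fix $i$, and fix $z$ with $\eta\ge1/N$ and $\eta\ge\kappa s^{10/9}/200$. Then $\|R_a\|\le N^{1/8}\eta$ for every configuration. Let $\phi:\R\to[0,1]$ be $1$-Lipschitz, equal to one below $20N^\delta$ and to zero above $21N^\delta$. Let $g_j$ be the real part of $\phi(\Lambda)G_{jj}$; the imaginary part is treated in the same way. Put
\[
f=\frac1N\sum_{j\ne i}\xi_{ij}g_j .
\]
We have $|g_j|\le CN^\delta$ and $|f|\le CN^{2\delta}$. By Lemma~\ref{lem:flip}, a flip at $a$ changes $g_j$ by at most $CN^{\delta-1/3}$. For $b\ne a$ it changes $\xi_b$ by at most $CN^\delta|J_{ab}|$, and $\sum_j|J_{a,(i,j)}|\le K\sqrt N$. So it changes $f$ by at most $\gamma=CN^{2\delta-1/3}$.

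By \eqref{rates}, $\xi_{ij}$ has mean zero given the other spins. We may thus subtract from $g_jf^{2l-1}$ its value at $\sigma_{ij}=1$, and we obtain
\[
\E f^{2l}=\frac1N\sum_{j\ne i}\E\big[\xi_{ij}\,g_jf^{2l-1}\big]\le C_lN^{4\delta-1/3}\,\E(|f|+\gamma)^{2l-2}.
\]
H\"older's inequality gives $\|f\|_{2l}\le C_lN^{2\delta-1/6}$ for every $l$. Hence $|f|\le N^{-1/8}$ w.o.p. Finally take a union bound over $i$ and over an $N^{-10}$-net of those $z$ with $|z|\le2N^{K+2}$. Since $G$ is $N^2$-Lipschitz in $z$, this covers all good points.
\end{proof}

Along a characteristic $\eta_s$ is monotone, and $d\eta_s/ds\ge\kappa/10$ at good times. Therefore
\begin{equation}\label{ints}
\int_{\text{good}}\frac{ds}{\eta_s}\le C\log N,\qquad\int_{\text{good}}\frac{ds}{\eta_s^2}\le CN^{1-\eps}.
\end{equation}

\begin{lemma}\label{lem:mart}
Consider the characteristic with a deterministic starting point $z_1=\zeta$, and let $x,y\in\cV$. Let $\mathcal M(s)$ be the compensated sum of those jumps of $G_{xy}$ which occur from a good state. Then $\sup_s|\mathcal M(s)|\le N^{-\eps/4}$ w.o.p., uniformly in $\zeta,x,y$.
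\end{lemma}

\begin{proof}
The characteristic is adapted, so $\mathcal M$ is a martingale. Its jumps are at most $N^{-1/3}$. We bound the density $\sum_ac_a|G^{(a)}_{xy}-G_{xy}|^2$ of its predictable quadratic variation using \eqref{expand}. By \eqref{R} the first term there contributes at most $CN^{\delta-1}|Gx|^2|Gy|^2$. The second term has $xy$-entry at most $2N^{-1/3}$ by Lemma~\ref{lem:flip}. By \eqref{abs} it therefore contributes at most $CN^{2\delta-1/3}|Gx||Gy|$. So the density is at most
\[
CN^{3\delta}\big(N^{-1}\eta_s^{-2}+N^{-1/3}\eta_s^{-1}\big),
\]
and by \eqref{ints} the total is at most $CN^{3\delta-\eps}$.

A real martingale starting at zero, with jumps at most $b$ and predictable quadratic variation at most $V$, exceeds $x$ with probability at most $\exp(-x^2/(2V+2bx))$ \cite[Lemma 2.1]{vdG}. Apply this to the real and imaginary parts of $\pm\mathcal M$.
\end{proof}

We can now prove the proposition. By Fubini's theorem and Markov's inequality, w.o.p.\ the second bound of Lemma~\ref{lem:drift} fails only on a set of times of measure at most $N^{-3}$. On that set we use the first bound. By \eqref{good} and \eqref{ints}, any characteristic which is good on $[s_0,s_1]$ then satisfies
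\[
\int_{s_0}^{s_1}\frac{\|\cE\|}{\eta_s}\,ds\le C\int_0^{s_1}s^{2/5-10/9}\,ds+CN^{-\eps/3}\log N\le C\big(s_1^{1/4}+N^{-\eps/4}\big).
\]
By \eqref{ward}, $|(G\cE G)_{xy}|\le\|\cE\|\Lambda/\eta$ and $|N^{-1}\tr G\cE G|\le\|\cE\|\im m/\eta$. The martingale part of $m$ is the average of those of the $G_{jj}$, and $\Lambda\ge\im m\ge\kappa/10$. Thus Lemma~\ref{lem:mart} gives both estimates, w.o.p., for all good pieces of characteristics whose starting point lies in an $N^{-10}$-net of $\{\im\zeta\ge1/N,\ |\zeta|\le N^{K+3}\}$.

We pass to all characteristics as in \cite{vSW}. Two characteristics satisfy
\[
|m_s(z_s)-m_s(z_s')|\le\frac{|z_s-z_s'|}2\Big(\frac{\im m_s(z_s)}{\eta_s}+\frac{\im m_s(z_s')}{\eta_s'}\Big)=\frac{|z_s-z_s'|}2\,\frac{d}{ds}\log(\eta_s\eta_s'),
\]
whence $|z_s-z_s'|\le|z_1-z_1'|\,(\eta_1\eta_1'/\eta_s\eta_s')^{1/2}$. A characteristic which is $9$-good on $[s_0,s_1]$ has $1/N\le\eta_1\le C$ and $|z_1|\le N^{K+3}$. So it stays within $N^{-8}$ of one from the net for $s\ge s_0$. Their resolvents differ by at most $N^{-6}$. Hence the latter is good on $[s_0,s_1]$, and its estimates carry over.\qed

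\subsection{Proof of Theorem~\ref{th:local}}

We prove a slightly stronger statement, which is needed in Section~\ref{sec:univ}.

\begin{proposition}\label{prop:strong}
Theorem~\ref{th:local} holds for $Y_{s_0}(\sigma)$ in place of $H$, uniformly in $0\le s_0\le N^{-9/10}$.
\end{proposition}

We work on the event of Proposition~\ref{prop:flow}. Fix a constant $T\in(0,1)$ with $e(T)\le1/10$ for large $N$. For $s_0\le T$, call $(s_0,z)$ \emph{regular} if it is $1$-good and the characteristic through it satisfies $\Lambda_s(z_s)\le N^\delta$ on $[s_0,T]$.

\begin{lemma}\label{lem:reg}
There is a constant $C_1\ge\kappa$ such that for every regular $(s_0,z)$ and all $s\in[s_0,T]$
\[
\Lambda_s(z_s)\le C_1,\qquad|m_s(z_s)-m_{s_0}(z)|\le2C_1e(s).
\]
Moreover, with $C_0=2C_1$,
\begin{equation}\label{upper}
\im m_s(z)<C_0\qquad\text{if $s\le T$ and $\eta\ge\max(N^{-\delta},C_0s)$.}
\end{equation}
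\end{lemma}

\begin{proof}
Let $\varrho=\im m_{s_0}(z)$, and let $s$ increase from $s_0$. As long as $\im m_s(z_s)$ stays in $[\varrho/2,2\varrho]$,
\[
\eta_s\ge\varrho\Big(s_0^{10/9}+\frac{s-s_0}2\Big)\ge\frac9{20}\,\varrho\,s^{10/9}.
\]
So the characteristic is $5$-good, and Proposition~\ref{prop:flow} gives $|m_s(z_s)-m_{s_0}(z)|\le2\varrho\,e(s)\le\varrho/5$. The jumps of $m_s$ are at most $N^{-1/3}$ by Lemma~\ref{lem:flip}. Hence $\im m_s(z_s)$ cannot leave $[\varrho/2,2\varrho]$ before $T$.

It follows that $\Lambda_T(z_T)\le1/\eta_T\le3\kappa^{-1}T^{-10/9}$. The second estimate of Proposition~\ref{prop:flow} gives $\sup\Lambda_s(z_s)\le\Lambda_T(z_T)+\frac1{10}\sup\Lambda_s(z_s)$. This proves the first assertion, since $\varrho\le\Lambda_{s_0}(z)$.

If \eqref{upper} fails, increase $\eta$ until $\im m_s=C_0$. The resulting point is regular, because $\Lambda\le1/\eta\le N^\delta$ along its characteristic. Then $C_0\le C_1$, a contradiction.
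\end{proof}

\begin{lemma}\label{lem:holder}
If $s_0\le N^{-9/10}$ and both $(s_0,z)$ and $(s_0,z')$ are regular, then
\[
|m_{s_0}(z)-m_{s_0}(z')|\le C\big(|z-z'|^{1/5}+N^{-\delta/8}\big).
\]
\end{lemma}

\begin{proof}
Call the two values $w$ and $w'$, and put $t=\max(|z-z'|^{4/5},N^{-\delta/2})$. As $|w|,|w'|\le C_1$, we may assume that $t$ is below a small constant. We must show $|w-w'|\le Ct^{1/4}$. Let $\omega=z_t$ and $\omega'=z_t'$. By Lemma~\ref{lem:reg},
\begin{equation}\label{sub}
m_t(\omega)=w+O(t^{1/4}),\qquad\omega=z+tw+O(t^{5/4}),
\end{equation}
and likewise for the primed quantities. Let $\langle\cdot\rangle$ denote integration against the eigenvalue distribution of $M_t$. Put $u(x)=1/(x-\omega)$ and $u'(x)=1/(x-\omega')$. Since $\im w\ge\kappa$,
\begin{equation}\label{u2}
t\langle|u|^2\rangle=\frac{t\im m_t(\omega)}{\im\omega}\le\frac{t\im w}{\eta+t\im w}+O(t^{1/4}),
\end{equation}
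and similarly for $u'$. In particular $t|\langle uu'\rangle|\le2$. Inserting \eqref{sub} into $m_t(\omega)-m_t(\omega')=(\omega-\omega')\langle uu'\rangle$ gives
\[
\big(1-t\langle uu'\rangle\big)(w-w')=O(t^{1/4}).
\]
It remains to bound the first factor from below. From $|u-\overline{u'}|\ge\im u$ we get
\[
2\re\big(1-t\langle uu'\rangle\big)\ge\big(1-t\langle|u|^2\rangle\big)+\big(1-t\langle|u'|^2\rangle\big)+t\langle(\im u)^2\rangle .
\]
The two brackets are at least $-Ct^{1/4}$ by \eqref{u2}. If $\eta\ge t$, the first is at least $(1+C_1)^{-1}-Ct^{1/4}$, and we are done.

If $\eta<t$, then $b=\im\omega$ lies in $[\kappa t/2,Ct]$. Take $R=8C_0/\kappa$. By \eqref{upper}, the region $|x-\re\omega|>Rb$ contributes at most
\[
\frac2R\,\im m_t(\re\omega+iRb)\le\frac\kappa4
\]
to $\langle\im u\rangle$, while $\langle\im u\rangle\ge\kappa/2$. On the complementary region $\im u\ge1/((1+R^2)b)$. Thus $t\langle(\im u)^2\rangle\ge\kappa t/(4(1+R^2)b)$, which is bounded below by a positive constant.
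\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strong}]
The matrix $M_{s_0}$ has the law of $Y_{s_0}(\sigma)$. Take $c=\delta/8$. The first assertion is \eqref{upper}.

As $\kappa$ is arbitrary, we may assume in the second that $\im m_{s_0}(z_*)\ge2\kappa$. The point $(s_0,z_*)$ is regular, since $\im z_*\ge N^{-\delta}$. Consider the segment from $z_*$ to $z$. Characteristics depend continuously on their initial point, so the regular points form a closed subset of this segment. At each of them Lemmas~\ref{lem:reg} and \ref{lem:holder} give, for small $r$,
\[
\sup_{s_0\le s\le T}\Lambda_s(z_s)\le C_1,\qquad\im m_{s_0}\ge\tfrac32\kappa,\qquad s_0^{10/9}\im m_{s_0}\le C_1/N .
\]
These bounds are strictly better than the definition requires, so the subset is also open. Hence $(s_0,z)$ is regular, and the two lemmas give the claim.
\end{proof}

\section{Proof of universality}\label{sec:univ}

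Fix $E,k,O,\chi$, and choose $\kappa>0$ with $\operatorname{supp}\chi\subset[\kappa,\infty)$. Let $\nu\in(0,1/200)$ be small depending on $k$, and put
\[
\eps=\frac{\nu}{10k},\qquad t=N^{-1+2\eps}.
\]
We use the matrices $Y_s=Y_s(\sigma)$ of Section~\ref{sec:local} for this $\eps$, with one Gibbs distributed $\sigma$ and $\cV=\{e_1,\dots,e_N\}$. Let $W$ be an independent GOE matrix with $\E W_{ij}^2=(1+\delta_{ij})/N$, and set
\[
H^s=Y_s+\sqrt s\,W,\qquad0\le s\le t .
\]
Thus $H^0=H$. For a symmetric matrix $Y$ let $\rho(Y)$ denote $\rho_N(E)$ computed from $Y$, and let $S(Y)$ denote the sum in Theorem~\ref{th:univ}. Put $F(\rho)=\chi(\rho)\int O(\alpha/\rho)p_k(\alpha)\,d\alpha$. This is a smooth function supported in $\operatorname{supp}\chi$.

\begin{proposition}\label{prop:compare}
We have $\E[\chi(\rho(H))S(H)]-\E[\chi(\rho(H^t))S(H^t)]\to0$ and $\E F(\rho(H))-\E F(\rho(H^t))\to0$.
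\end{proposition}

\begin{proposition}\label{prop:gauss}
We have $\E[\chi(\rho(H^t))S(H^t)]-\E F(\rho(H^t))\to0$.
\end{proposition}

Together these are Theorem~\ref{th:univ}. All quantities below are deterministically bounded by a power of $N$, so we may neglect the complement of any event that holds w.o.p. In particular we assume $\|W\|\le3$. We also note that
\begin{equation}\label{rholip}
|\rho(Y)-\rho(Y')|\le\|Y-Y'\|\log^2N .
\end{equation}
Both proofs use the following a priori bound.

\begin{lemma}\label{lem:apriori}
Let $s\le t$ and $|E'-E|\le N^{-1/2}$. W.o.p., uniformly in $s$ and $E'$, if $\rho(Y_s)\ge\kappa/2$ then $H^s$ satisfies
\[
\Lambda(E'+i\eta)\le CN^{-1+3\eps}/\eta\qquad\text{for }0<\eta\le N^{-1+3\eps}.
\]
\end{lemma}

\begin{proof}
First let $\eta=N^{-1+3\eps}$. By Proposition~\ref{prop:strong}, $\Lambda\le C$ for $Y_s$. Condition on $Y_s$ and add a symmetric Brownian motion $W_u$, $0\le u\le s$, which ends at $\sqrt s\,W$. It\^o's formula gives
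\[
dG=-G\,dW_u\,G+(mG^2+N^{-1}G^3)\,du .
\]
Stop when $\Lambda$ reaches $2C$. By \eqref{ward} each entry has total drift $O(s/\eta)=O(N^{-\eps})$ and quadratic variation $O(s/N\eta^2)=O(N^{-4\eps})$. So w.o.p.\ the process is not stopped. For smaller $\eta$ use $|\partial_\eta G_{xy}|\le\Lambda/\eta$, which shows that $\eta\Lambda$ is nondecreasing in $\eta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:compare}}

Let $0\le n\le k$ and $z_l=E+x_l/N+iN^{-1-\nu}$ with bounded $x_1,\dots,x_n$. Consider
\[
\Phi(Y)=\chi(\rho(Y))\prod_{l=1}^n\im m_Y(z_l).
\]
We claim that, uniformly in the $x_l$ and in $0<s\le t$,
\begin{equation}\label{claim}
\Big|\frac d{ds}\E\Phi(H^s)\Big|\le N^{1/2+C_k\nu},
\end{equation}
where the exponent $C_k$ depends only on $k$. For small $\nu$ this implies $\E\Phi(H)-\E\Phi(H^t)\to0$.

We treat the motion of $Y_s$ by \eqref{dirichlet} and the Gaussian part by integration by parts. This gives
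\begin{align}
\frac d{ds}\E\Phi(H^s)={}&\frac1{2N}\sum_a\E\Big[D^2\Phi(H^s)[B_a,B_a]-\theta_a\int_0^1D^2\Phi(H^{s,a,u})[Z_a,Z_a]\,du\Big]\notag\\
&+\frac1N\sum_i\E\,D^2\Phi(H^s)[e_ie_i^T,e_ie_i^T],\label{deriv}
\end{align}
where $H^{s,a,u}=H^s+u\Delta_a$. By Lemma~\ref{lem:cutoff} we may set $\theta_a=1$. By \eqref{rholip} all terms vanish unless $\rho(Y_s)\ge\kappa/2$. In that case Lemma~\ref{lem:apriori}, \eqref{R} and Lemma~\ref{lem:flip} show that at every $z_l$ and for all the matrices $H^{s,a,u}$
\[
\Lambda\le N^{2\nu},\qquad\|R_a\|\le N^{-1+3\eps}\le N^{2\nu}\eta .
\]

\emph{Single derivatives.} Let $p\le3$, and let each of $V_1,\dots,V_p$ be one of $B_a$, $R_a$, $e_ie_i^T$. Then $D^pm(z_l)[V_1,\dots,V_p]$ is a signed sum of terms $N^{-1}\tr(G^2V_1G\cdots GV_p)$ with the $V$'s permuted. If all $V$'s equal $R_a$, such a term is at most $(\|R_a\|/\eta)^p\im m$.

Otherwise cut the trace at each $B_a$ or $e_ie_i^T$. This leaves at most $2^p$ products of entries $(GP_1G\cdots P_qG)_{jj'}$. Here each $P$ is $R_a$, except for one identity matrix which comes from $G^2$. By \eqref{ward} such an entry is at most $\Lambda\prod(\|P\|/\eta)$, and the identity is compensated by $1/(N\eta)=N^\nu$. So all these derivatives are at most $N^{C\nu}$. The corresponding derivatives of $\rho$ are at most $C\log^4N$.

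Hence the derivatives of $\Phi$ of order at most three in these directions are bounded by $N^{C_k\nu}$. This controls the last sum in \eqref{deriv}. It also allows us to replace $H^{s,a,u}$ by $H^s$, with a total error $N^{-1}\cdot N^2\cdot N^{-1/2+C_k\nu}$.

\emph{The sum over $a$.} What remains is $N^{-1}\sum_aD^2\Phi(H^s)[R_a,V_a]$ with $V_a=B_a+Z_a$. Up to factors of size $N^{C_k\nu}$ which do not depend on $a$, it consists of the two sums below. In them $G$ and $G'$ are resolvents of $H^s$ at the points $z_l$ or $E+i/\log N$, or their adjoints. Expand both in an eigenbasis of $H^s$, and apply the Cauchy--Schwarz inequality in $a$ together with \eqref{R}. Using $\tr|G|^2\le N^{2+3\nu}$ and $\tr|G|\le(N\tr|G|^2)^{1/2}$, we get
\begin{align*}
\frac1{N^2}\sum_a|\tr(G^2R_aGV_a)|&\le\frac{Cs^{1-\delta}}{N^2}\,\tr|G|^2\,\tr|G|\le N^{1/2+C\nu},\\
\frac1{N^3}\sum_a|\tr(G^2R_a)\,\tr(G'^2V_a)|&\le\frac{Cs^{1-\delta}}{N^3}\,\tr|G|^2\,\tr|G'|^2\le N^{C\nu}.
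\end{align*}
This proves \eqref{claim}. The case $n=0$, with $F$ in place of $\chi$, is the second assertion of the proposition.

\emph{Removal of the smoothing.} Put $\xi_j=N(\lambda_j-E)$. By inclusion and exclusion, $S$ is a linear combination of unrestricted sums $\sum\widetilde O(\xi_{j_1},\dots,\xi_{j_n})$ with $n\le k$ and $\widetilde O\in C_c^\infty(\R^n)$. Convolve $\widetilde O$ in each variable with the Poisson kernel of width $N^{-\nu}$. The sum then becomes $\pi^{-n}\int\widetilde O(x)\prod_l\im m(z_l)\,dx$, to which \eqref{claim} applies.

The convolution changes $\widetilde O(x)$ by at most $CN^{-\nu}\prod_l(1+x_l^2)^{-1}$. By Lemma~\ref{lem:apriori}, on the support of the cutoff,
\begin{equation}\label{count}
\sum_j(1+\xi_j^2)^{-1}=\im m(E+i/N)\le CN^{3\eps}.
\end{equation}
So the error is $O(N^{-\nu+3k\eps})=o(1)$, both for $H$ and for $H^t$.\qed

\subsection{Proof of Proposition~\ref{prop:gauss}}

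We use the following result.

\begin{theorem}[{\cite[Theorem 2.2]{LSY}}]\label{th:LSY}
Let $V$ be a deterministic real symmetric matrix with $\|V\|\le N^C$. Suppose that $c\le\im m_V(E'+i\eta)\le C$ for $|E'-E|\le\Gamma$ and $g\le\eta\le10$. Assume that for some fixed $\gamma>0$
\[
N^{-1+\gamma}\le g\le N^{-\gamma},\qquad\Gamma\le N^{-\gamma},\qquad gN^\gamma\le t\le N^{-\gamma}\Gamma^2 .
\]
Let $m_{\rm fc}(z)$ be the unique solution with positive imaginary part of $m_{\rm fc}=m_V(z+tm_{\rm fc})$, and let $\rho_{\rm fc}=\pi^{-1}\im m_{\rm fc}(E+i0)$. Then for the eigenvalues of $V+\sqrt t\,W$ the correlation functions of $\{N\rho_{\rm fc}(\lambda_j-E)\}_j$, tested against functions in $C_c^\infty$, converge to the $p_k$.
\end{theorem}

In \cite{LSY} the matrix $V$ is diagonal, which is no restriction because $W$ is orthogonally invariant.

By \eqref{rholip} and \eqref{count} we may replace $\rho(H^t)$ by $\rho(Y_t)$ in both terms of the proposition. Condition on $V=Y_t$. We may assume that $\rho(V)\in\operatorname{supp}\chi$ and that $V$ satisfies the conclusions of Proposition~\ref{prop:strong}. Put $z_*=E+i/\log N$ and $w_*=m_V(z_*)$.

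We check the hypotheses with $g=N^{-1+\eps}$, $\Gamma=N^{-1/4}$ and $\gamma=\eps$. For $\eta$ below a small constant, the bounds on $\im m_V$ follow from Proposition~\ref{prop:strong}. They extend to $\eta\le10$ because $\im m_V\le1/\eta$ and $\eta\im m_V$ is nondecreasing in $\eta$.

To identify $\rho_{\rm fc}$, let $z=E+i\eta$ with $0<\eta\le t$, and let $|w-w_*|\le\frac12\im w_*$. Then $z+tw$ has imaginary part at least $N^{-1+\eps}$ and is within $o(1)$ of $z_*$. Hence $w\mapsto m_V(z+tw)$ maps this disc into an $o(1)$-neighbourhood of its centre. By Brouwer's theorem it has a fixed point there, which must be $m_{\rm fc}(z)$. Thus $\rho_{\rm fc}=\rho(V)+o(1)$.

Theorem~\ref{th:LSY} now gives
\[
\E[S(H^t)\mid V]=\int O\big(\alpha/\rho(V)\big)p_k(\alpha)\,d\alpha+o(1).
\]
The error is uniform in $V$. Indeed, the theorem applies to every sequence of such matrices, and one can pass to a subsequence along which $\rho(V)$ converges. Multiplying by $\chi(\rho(V))$ and taking expectations finishes the proof.\qed

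\section{Magnets, random graphs and spin glasses}\label{sec:ex}

In this section we start from a system of spins $\tau_\alpha$ which may depend on $N$. We assign distinct sites $\alpha(i,j)$ to the positions $i\le j$ in an arbitrary deterministic way, and we set $X_N(i,j)=X_N(j,i)=\tau_{\alpha(i,j)}$. Setting the diagonal to zero is also allowed.

\begin{proposition}\label{prop:summable}
Let the spins take values in a fixed finite set $\Sigma\subset\R$ with at least two elements. Let their law be a Gibbs measure, in finite or infinite volume and with any boundary condition, for an interaction $(\Psi_S)$ with
\[
\sup_\alpha\sum_{S\ni\alpha}|S|\,\|\Psi_S\|_\infty\le K .
\]
Then $X_N/\sqrt N$ is a spin ensemble.
\end{proposition}

\begin{proof}
Identify $I$ with the sites placed above the diagonal. For $a\in I$ draw $\tau_a'$ uniformly from $\Sigma\setminus\{\tau_a\}$, independently given $\tau$. Condition on the unordered pairs $\{\tau_a,\tau_a'\}$ and on all spins outside $I$. The conditional law of $(\tau_a)_{a\in I}$ is the Gibbs measure restricted to the product of these pairs.

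Write $\tau_a$ as the midpoint of its pair plus $d_a\sigma_a$. Put the midpoints and the diagonal, divided by $\sqrt N$, into $A$. Then $|h_a|\le\sum_{S\ni a}\|\Psi_S\|_\infty\le K$ and $\sum_b|J_{ab}|\le\sum_{S\ni a}|S|\|\Psi_S\|_\infty\le K$. This gives \eqref{A1} and \eqref{A2}.
\end{proof}

Theorems~\ref{th:local} and \ref{th:univ} therefore hold for each of the following models, with arbitrary fixed values of the parameters.
\begin{enumerate}
\item The Ising ensemble of Definition~\ref{def:ising}, and likewise Ising and Potts models in any dimension with summable couplings of either sign.
\item The full and the diagonal Curie--Weiss ensembles of \cite{HKW,FL}.
\item Adjacency matrices of dense exponential random graphs. Here a graph has weight $\exp(N^2\sum_l\beta_lt_l)$, where the $t_l$ are the homomorphism densities of finitely many fixed graphs. A fixed graph with $v$ vertices contributes terms of size $O(N^{2-v})$, and $O(N^{v-2})$ of them involve a given edge.
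\end{enumerate}
In particular, suppose that an ensemble as in Proposition~\ref{prop:summable} is approximately uncorrelated in the sense of \cite{HKW}. Then their semicircle law and Corollary~\ref{cor} give $\mathrm{Sine}_1$ statistics at every $E\in(-2,2)$.

The couplings of mean field spin glasses are not summable. It is for them that we need the operator norm in \eqref{A1} and unbounded fields in \eqref{A2}.

\begin{proposition}
Consider $M\ge N(N+1)/2$ spins $\tau_\alpha=\pm1$ with Hamiltonian
\[
U(\tau)=\sum_{1\le|S|\le P}g_S\prod_{\alpha\in S}\tau_\alpha ,
\]
where $P$ is fixed and the $g_S$ are independent centred Gaussian variables of variance at most $KM^{1-|S|}$. After conditioning the couplings on an event of probability at least $1-e^{-M}$, the matrix $X_N/\sqrt N$ is a spin ensemble. Hence Theorems~\ref{th:local} and \ref{th:univ} hold for it, with or without this conditioning.
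\end{proposition}

\begin{proof}
It suffices to check \eqref{A1} and \eqref{A2} for the whole system, since we may include the spins outside $I$ in the data.

For fixed $\tau$ and a unit vector $x$, the variable $x^TJ(\tau)x$ is centred Gaussian with variance at most
\[
CK\sum_SM^{1-|S|}\sum_{\alpha\ne\alpha'\in S}x_\alpha^2x_{\alpha'}^2\le C'/M .
\]
A union bound over the $2^M$ configurations and over a $1/4$-net of the sphere with at most $9^M$ points gives $\max_\tau\|J(\tau)\|\le C$ with probability at least $1-e^{-M}$. This is the event on which we condition.

Fix a set $S_0$ of sites. Write $U=U_0+U_1$, where $U_1$ collects the terms meeting $S_0$, and let $\langle\cdot\rangle_0$ be the Gibbs average for $U_0$. Under it the spins in $S_0$ are uniform and independent of the rest. So $\langle U_1\rangle_0=0$, and $\langle e^{U_1}\rangle_0\ge1$ by Jensen's inequality. Therefore
\[
\E\exp\Big(\lambda\sum_{\alpha\in S_0}|h_\alpha|\Big)\le\sum_{\varsigma\in\{-1,1\}^{S_0}}\E\Big\langle\exp\Big(U_1+\lambda\sum_{\alpha\in S_0}\varsigma_\alpha h_\alpha\Big)\Big\rangle_0 .
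\]
For fixed $\tau$ the exponent on the right is a centred Gaussian variable which is independent of $U_0$. Its variance is at most $C(1+\lambda)^2|S_0|$. This proves \eqref{A2}, and the conditioning at most doubles $K_\lambda$.
\end{proof}

This covers the Sherrington--Kirkpatrick model and the mixed $p$-spin models at every positive temperature. The result also holds for typical couplings. Conditioning them on any event whose probability is bounded below preserves the assumptions. So the expression in Theorem~\ref{th:univ}, averaged over the spins only, tends to zero in probability.

\end{document}
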